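\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\SL}{\operatorname{SL}}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Iterated moments of Dirichlet $L$-functions\\ beyond the convexity barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be prime. We average a product of $k$ factors $|L(\frac12,\chi_1^{a_1}\cdots\chi_d^{a_d})|^2$ over $d$ characters modulo $q$. For exponent vectors in general position and $k<2d+\frac14\lfloor d/2\rfloor$, we obtain the full asymptotic formula with a power saving. For large $d$ this allows about $17/4$ $L$-functions per variable, whereas the large sieve stops at $4$.

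We also evaluate the mean of $\prod_{i\bmod r}|L(\frac12,\chi_i)L(\frac12,\chi_i\chi_{i+1})|^2$ over $\chi_1\cdots\chi_r=1$ for every $r\geq11$. The first case has $44$ $L$-functions in $10$ variables. All results are unconditional.
\end{abstract}

\section{Introduction}

The difficulty of a moment of $L$-functions is commonly measured by the logarithm of the conductor of the product being averaged, divided by the logarithm of the size of the family. The value $4$ is critical. It is the limit of what the large sieve can give, and at this value a bound of the expected size matches the convexity bound for a single term.

For Dirichlet characters modulo a prime $q$, the critical case is the fourth moment. Heath-Brown~\cite{HB81} found its leading term, and Young~\cite{You} obtained the full main term with a power saving (see also~\cite{BFKMM}). Bettin~\cite{Bet} then introduced and evaluated the iterated moments
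\begin{equation}\label{bettin}
\frac1{\varphi(q)^{d}}\sideset{}{^*}\sum_{\chi_1,\dots,\chi_d}|L(\tfrac12,\chi_1)|^2\cdots|L(\tfrac12,\chi_d)|^2|L(\tfrac12,\chi_1\cdots\chi_d)|^2 ,\qquad d\geq2,
\end{equation}
which have $2d+2$ $L$-functions in $d$ variables. Here and below, a star means that every $L$-function in the sum has a primitive character. Nordentoft~\cite{Nor} treated the analogue with $d+1$ $L$-functions. Fouvry, Kowalski and Michel~\cite{FKM} posed the problem for arbitrary monomials in the characters, under the name of \emph{toroidal families}. They studied two $L$-functions in one variable and, with Sawin~\cite{FKMS}, three. As far as we know, no moment of this kind has been evaluated with more than four $L$-functions per variable. In this paper we pass that threshold.

For $a=(a_1,\dots,a_d)\in\Z^d$ write $\bchi^{a}=\chi_1^{a_1}\cdots\chi_d^{a_d}$. To a system $\A=(\mathbf a_1,\dots,\mathbf a_k)$ of vectors $\mathbf a_j=(a_{j,1},\dots,a_{j,d})\in\Z^d$ we attach the moment
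\[
M_\A(q):=\frac1{\varphi(q)^d}\sideset{}{^*}\sum_{\chi_1,\dots,\chi_d\bmod q}\ \prod_{j=1}^k|L(\tfrac12,\bchi^{\mathbf a_j})|^2 .
\]
To describe the main term, define the height of a fraction $b=\pm m/n$ in lowest terms by $\hgt(b):=mn$. Put
\[
w_x(b):=\frac1{\sqrt{\hgt(b)}}\times\begin{cases}x-\log(8\pi\hgt(b))+\gamma&\text{if }b>0,\\-\pi/2&\text{if }b<0,\end{cases}
\]
and
\begin{equation}\label{poly}
P_\A(x):=\sum_{\substack{b_1,\dots,b_k\in\Q^\times\\ \prod_jb_j^{a_{j,i}}=1\ (1\leq i\leq d)}}w_x(b_1)\cdots w_x(b_k).
\end{equation}

\begin{theo}\label{t1}
Let $k\geq d\geq2$, and suppose that any $d$ of the vectors $\mathbf a_1,\dots,\mathbf a_k\in\Z^d$ are linearly independent. If
\begin{equation}\label{range}
k<2d+\tfrac14\lfloor d/2\rfloor,
\end{equation}
then there is $\delta=\delta(\A)>0$ such that for all primes $q$
\[
M_\A(q)=P_\A(\log q)+O_\A(q^{-\delta}).
\]
The series~\eqref{poly} converges absolutely and defines a polynomial of degree $k$, with leading coefficient
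\begin{equation}\label{lead}
\prod_p\Big(1-\frac1p\Big)^k\int_{[0,1]^d}\prod_{j=1}^k\Big|1-\frac{e^{2\pi i\,\mathbf a_j\cdot\theta}}{\sqrt p}\Big|^{-2}d\theta .
\end{equation}
\end{theo}

\begin{remark}
The range~\eqref{range} contains the critical case $k=2d$ for every $d\geq2$, and goes beyond it for every $d\geq10$. The threshold is a real one. Take $\mathbf a_j=(1,j,\dots,j^{d-1})$ and keep only the term $(\chi,1,\dots,1)$. Then $M_\A(q)\ll q^\eps$ gives $L(\frac12,\chi)\ll q^{d/(2k)+\eps}$. So for $k>2d$ even the upper bound in Theorem~\ref{t1} implies subconvexity for every character modulo $q$. Our proof goes the other way: it turns a subconvex bound into an asymptotic formula.
\end{remark}

\begin{remark}
For~\eqref{bettin} we have $k=d+1$ and
\[
P_\A(x)=\sum_{n\geq1}\frac{2^{\nu(n)}}{n^{k/2}}\Big((x-\log8\pi n+\gamma)^k+(-\tfrac\pi2)^k\Big),
\]
where $\nu(n)$ counts the primes dividing $n$. This agrees with the computation in~\cite[\S2.1]{Bet}. Bettin's error term in this case is much better than ours, which we have not optimized.
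\end{remark}

\subsection{An iterated eighth moment}

Special systems allow a larger ratio. With indices taken modulo $r$, let
\[
N_r(q):=\frac1{\varphi(q)^{r-1}}\sideset{}{^*}\sum_{\chi_1\cdots\chi_r=1}\ \prod_{i\bmod r}|L(\tfrac12,\chi_i)|^2|L(\tfrac12,\chi_i\chi_{i+1})|^2 .
\]
Substituting $\chi_i=\psi_i\overline{\psi}_{i-1}$ gives $N_r(q)=M_{\mathcal C_r}(q)$, where $\mathcal C_r$ consists of the $2r$ vectors $e_i-e_{i-1}$ and $e_{i+1}-e_{i-1}$ in $\Z^r$. Each $\psi_i$ occurs in eight $L$-functions. In the language of~\cite{Bet}, this is an iterated eighth moment, and~\eqref{bettin} is an iterated fourth moment.

\begin{theo}\label{t2}
For each $r\geq11$ there is $\delta>0$ such that for all primes $q$
\[
N_r(q)=P_{\mathcal C_r}(\log q)+O_r(q^{-\delta}),
\]
where $P_{\mathcal C_r}$ is a polynomial of degree $2r$.
\end{theo}

Having several variables is essential to our method. We obtain nothing new on the ordinary sixth moment. Nor do we evaluate the second moment in Chinta's biquadratic family~\cite{Chi}, a problem raised in~\cite{Bet}.

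\subsection{A convolution inequality}

Both theorems rest on the next inequality. Let $\X$ be the group of characters modulo $q$, with identity $\chi_0$. We write $\E$ for an average, and take $L^p$-norms on $\X$ with respect to the uniform probability measure. Set
\[
W(\chi):=|L(\tfrac12,\chi)|^2\quad(\chi\neq\chi_0),\qquad W(\chi_0):=0,\qquad Z:=\max(1,\sqrt W).
\]

\begin{theo}\label{t3}
For $q$ prime, $\eps>0$ and all $f,g:\X\to\R_{\geq0}$ we have
\begin{align}
\E_{\chi,\psi}\,f(\chi)g(\psi)Z(\chi\psi)^{7/2}&\ll_\eps q^\eps\|f\|_{8/5}\|g\|_{8/5},\label{c1}\\
\E_{\chi,\psi}\,f(\chi)g(\psi)Z(\chi)^{5/4}Z(\chi\psi)^2Z(\psi)^{5/4}&\ll_\eps q^\eps\|f\|_2\|g\|_2.\label{c2}
\end{align}
\end{theo}

To deduce~\eqref{c1} from Young's convolution inequality one would need $\E Z^{14/3}\ll q^\eps$, which is not known.

\subsection{Brief outline of the proof}

We never expand the whole product into a divisor sum. Instead we first prove an upper bound for $M_\A(q)$ in which every exponent $2$ is raised slightly. The fourth moment limits the number of large values of $L(\frac12,\chi)$. A bilinear estimate limits how often $L(\frac12,\chi\psi)$ is large when $\chi$ and $\psi$ run over two given sets. Together with a subconvex bound, these give Theorem~\ref{t3}. We then apply a tensor power of~\eqref{c1} to two halves of the variables.

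The spare room in the upper bound lets us discard all values of $W$ exceeding a small power of $q$. After that, the Cauchy--Schwarz inequality replaces each factor by a short Dirichlet polynomial, provided that the difference is small in the Gowers $U^3$-norm. To prove this we take the Fourier transform of $W$, which is the twisted second moment studied in~\cite{Bet}. Its hardest piece is handled by the equidistribution of Hecke points.

Several ingredients are borrowed. The bilinear estimate is a form of Heath-Brown's theorem on double zeta sums~\cite{HB79}, and we include a proof of the version we need. That theorem is also used to control the additive structure of large values by Guth and Maynard~\cite{GM} and, for characters, in~\cite{CGL}. The use of Gowers norms for linear forms follows Green and Tao~\cite{GT}. Averaging over small prime dilates comes from~\cite{Kat,BSZ}, and combining such averages with equidistribution comes from Venkatesh~\cite{Ven}.

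\subsection{The structure of the paper}

Section~\ref{s2} deduces Theorems~\ref{t1} and~\ref{t2} from a more general statement and an upper bound. Section~\ref{s3} collects lemmas on Dirichlet polynomials. We prove Theorem~\ref{t3} in Section~\ref{s4} and the upper bound in Section~\ref{s5}. Section~\ref{s6} contains the $U^3$ estimate, and Section~\ref{s7} extracts the main term.

\section{Systems of complexity two and the deduction of the main theorems}\label{s2}

From now on $q$ is a large prime, and $A\prec B$ means that $A\ll_\eps q^\eps B$ for every $\eps>0$. Implied constants may depend on $\A$. We often identify $\X$ with $\Z/(q-1)\Z$, so that $\bchi^{\mathbf a}$ becomes a linear form $\mathbf a\cdot x$.

As in~\cite{GT}, we say that $\A$ has \emph{complexity at most two} if the following holds for each $j$. There are $u_1,u_2,u_3\in\Z^d$, none orthogonal to $\mathbf a_j$, such that every $\mathbf a_l$ with $l\neq j$ is orthogonal to at least one of them. The vectors of such a system are non-zero and pairwise non-proportional.

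\begin{theo}\label{t4}
Let $\A$ have complexity at most two. Suppose that for some $\eta>0$
\begin{equation}\label{hyp}
\E_{\bchi\in\X^d}\prod_{j=1}^kZ(\bchi^{\mathbf a_j})^{2+\eta}\prec1 .
\end{equation}
Then all the conclusions of Theorem~\ref{t1} hold for $\A$.
\end{theo}

\begin{lemma}\label{upper}
The systems in Theorems~\ref{t1} and~\ref{t2} satisfy~\eqref{hyp} for some $\eta>0$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{t1} and~\ref{t2}]
It remains to check the complexity. In Theorem~\ref{t1}, condition~\eqref{range} gives $k-1\leq3(d-1)$. So the vectors other than $\mathbf a_j$ can be split into three sets of size at most $d-1$. None of these sets spans a space containing $\mathbf a_j$, and this provides $u_1,u_2,u_3$. In Theorem~\ref{t2}, for the vector $e_i-e_{i'}$ we take $u_1=e_i$ and $u_2=u_3=e_{i'}$.
\end{proof}

\section{The approximate functional equation and the large sieve}\label{s3}

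In sums involving $\chi(b)$, the variable $b$ runs over non-zero rationals with $q\nmid\hgt(b)$.

\begin{lemma}\label{afe}
For $\chi\neq\chi_0$ we have $W(\chi)=\sum_bc(b)\chi(b)$, where
\[
c(b)=\hgt(b)^{-1/2}\,U_{\operatorname{sgn}b}(\hgt(b)/q).
\]
The functions $U_\pm$ are real and smooth, and $x^jU_\pm^{(j)}(x)\ll_{j,A}(1+|\log x|)(1+x)^{-A}$ uniformly in $q$. If $\hgt(b)\leq q$, then
\begin{equation}\label{cw}
c(b)=w_{\log q}(b)+O\big(\hgt(b)^{-1/2}(\hgt(b)/q)^{1/4}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(-1)=(-1)^{\kappa}$ with $\kappa\in\{0,1\}$, and put $g_\kappa(s):=\Gamma(\frac14+\frac{\kappa+s}2)^2/\Gamma(\frac14+\frac\kappa2)^2$. The function $(q/\pi)^sg_\kappa(s)L(\frac12+s,\chi)L(\frac12+s,\overline\chi)$ is entire and even. Hence
\[
W(\chi)=\frac2{2\pi i}\int_{(2)}(q/\pi)^sg_\kappa(s)\sum_{m,n\geq1}\frac{\chi(m)\overline\chi(n)}{(mn)^{1/2+s}}\,\frac{ds}s .
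\]
Removing the common factor of $m$ and $n$ gives the stated formula, with
\[
U_\pm(x):=\frac1{2\pi i}\int_{(2)}(g_0(s)\pm g_1(s))\,\zeta(1+2s)(1-q^{-1-2s})(\pi x)^{-s}\frac{ds}s .
\]
We move the contour to the right if $x\geq1$, and to $\Re s=-\frac14$ if $x\leq1$. We have $g_\kappa'(0)=-\gamma-\log8-(-1)^\kappa\pi/2$. So the residues at $s=0$ are $\gamma-\log8\pi x$ for $U_+$ and $-\pi/2$ for $U_-$, up to $O(q^{-1}(\log q+|\log x|))$. The assertions follow.
\end{proof}

\begin{lemma}\label{ls}
Let $\ell\geq1$ be a fixed integer and let $1\leq T\leq q^{O(1)}$. For all complex numbers $\beta(b)$,
\[
\Big\|\sum_{\hgt(b)\leq T}\beta(b)\chi(b)\Big\|_{2\ell}^2\prec\Big(1+\frac{T^\ell}q\Big)^{1/\ell}\sum_b|\beta(b)|^2 .
\]
\end{lemma}

\begin{proof}
Consider the reduced fractions $m/n$ with $|m|\leq M$ and $0<n\leq N$ in a given class modulo $q$. They give pairwise non-proportional points $(m,n)$ of a lattice of covolume $q$. Order these by slope. Consecutive points form, with the origin, non-overlapping triangles of area at least $q/2$, so there are $O(1+MN/q)$ points. By dyadic subdivision, each class contains $\prec1+T/q$ rationals of height at most $T$. Orthogonality now gives the case $\ell=1$.

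For general $\ell$ we apply this case to the $\ell$-th power of the sum. It remains to show that $\|\beta^{*\ell}\|_2\prec\|\beta\|_2^\ell$, where the convolution and the norms are on $\Q^\times$ with counting measure. We may assume that $\beta\geq0$ is supported on positive rationals. Then
\[
\|\beta^{*\ell}\|_2^2=\sum_{\substack{m_1\cdots m_{2\ell}=n_1\cdots n_{2\ell}\\(m_i,n_i)=1}}\ \prod_{i=1}^{2\ell}\beta_i(m_i/n_i),\qquad\text{where }\beta_i(b)=\beta(b^{\pm1}).
\]
Each solution can be written as $m_i=\prod_jg_{ij}$ and $n_j=\prod_ig_{ij}$, and coprimality forces $g_{ii}=1$. Every other variable $g_{ij}$ occurs in exactly two of the $2\ell$ factors. By repeated Cauchy--Schwarz (Finner's inequality~\cite{Fin}), the sum is at most
\[
\prod_{i=1}^{2\ell}\Big(\sum_{(m,n)=1}\beta_i(m/n)^2d_{2\ell}(m)d_{2\ell}(n)\Big)^{1/2}\prec\|\beta\|_2^{2\ell}.\qedhere
\]
\end{proof}

We shall use the two bounds
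\begin{equation}\label{inputs}
\E\,Z^4\prec1,\qquad\max_\chi Z(\chi)\prec q^{1/6}.
\end{equation}
The first is classical, and also follows from Lemmas~\ref{afe} and~\ref{ls}. The second is the theorem of Petrow and Young~\cite{PY} that $L(\frac12,\chi)\ll_\eps q^{1/6+\eps}$ for primitive $\chi$ of cube-free conductor $q$.

\begin{lemma}\label{hb}
Let $S,S'\subseteq\X$ be non-empty sets of densities $\sigma,\sigma'$. Then
\[
\E_{\chi,\psi}\,1_S(\chi)1_{S'}(\psi)Z(\chi\psi)^2\prec h(\sigma)h(\sigma'),\qquad h(\sigma):=\sigma+\sigma^{5/8}q^{-1/8}.
\]
\end{lemma}

\begin{proof}
We use $Z^2\leq1+W$ and insert Lemma~\ref{afe}. At $\chi_0$ the series in that lemma is $\prec q^{1/2}$. So the pairs with $\chi\psi=\chi_0$ cause an error $\prec q^{-1/2}\min(\sigma,\sigma')$. This is acceptable, because $\sigma\geq1/q$ gives $h(\sigma)\geq\sigma^{1/2}q^{-1/4}$.

Put $\widehat S(b):=\E_\chi1_S(\chi)\chi(b)$. We are left with $\sum_bc(b)\widehat S(b)\widehat{S'}(b)$. By dyadic subdivision and Cauchy--Schwarz, it suffices to show that
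\[
\Sigma_T:=T^{-1/2}\sum_{\hgt(b)\leq T}|\widehat S(b)|^2\prec\sigma^2+\sigma^{5/4}q^{-1/4}\qquad(1\leq T\prec q).
\]
Duality, H\"older's inequality and Lemma~\ref{ls} give, for each fixed $\ell$,
\[
\Sigma_T\prec T^{-1/2}\sigma^{2-1/\ell}(1+T^\ell/q)^{1/\ell}.
\]
If $T\geq q^{1/2}$, the choices $\ell=1$ and $\ell=2$ give $\sigma T^{-1/2}$ and $\sigma^{3/2}T^{1/2}q^{-1/2}$. Their geometric mean is $\sigma^{5/4}q^{-1/4}$.

If $q^\eps\leq T<q^{1/2}$, choose $2\leq\ell\leq1/\eps$ with $T^\ell\leq q<T^{\ell+1}$. Then $T^{1/2}\geq q^{1/(3\ell)}$, and so
\[
\Sigma_T\prec\sigma^2(\sigma q^{1/3})^{-1/\ell}\leq\sigma^2\big(1+(\sigma q^{1/3})^{-3/4}\big)=\sigma^2+\sigma^{5/4}q^{-1/4}.
\]
If $T<q^\eps$, the trivial bound $|\widehat S(b)|\leq\sigma$ suffices.
\end{proof}

\section{Proof of Theorem~\ref{t3}}\label{s4}

Normalize the norms on the right-hand side to be $1$. The values of $f$ and $g$ below $q^{-10}$ are negligible, and the other values lie in $O(\log q)$ dyadic ranges. So it is enough to treat $f=1_S$ and $g=1_{S'}$, for sets of densities $\sigma\geq\sigma'$.

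For~\eqref{c1}, let $\tau$ be the density in $\X^2$ of the pairs $(\chi,\psi)\in S\times S'$ with $V\leq Z(\chi\psi)<2V$. By~\eqref{inputs} we may assume that $1\leq V\prec q^{1/6}$. We must show that $V^{7/2}\tau\prec(\sigma\sigma')^{5/8}$. The fourth moment and Lemma~\ref{hb} give
\[
V^4\tau\prec\sigma',\qquad V^2\tau\prec h(\sigma)h(\sigma').
\]
If $\sigma\leq q^{-1/3}$, the second bound yields
\begin{equation}\label{useweyl}
V^{7/2}\tau\prec V^{3/2}q^{-1/4}(\sigma\sigma')^{5/8}\prec(\sigma\sigma')^{5/8}.
\end{equation}
If $\sigma>q^{-1/3}$, then $h(\sigma)\leq2\sigma$ and $h(\sigma')\leq2\sigma^{3/8}(\sigma')^{5/8}$. Therefore
\[
V^{7/2}\tau=(V^4\tau)^{3/4}(V^2\tau)^{1/4}\prec\sigma^{11/32}(\sigma')^{29/32}\leq(\sigma\sigma')^{5/8}.
\]

For~\eqref{c2}, we may also assume that $Z\asymp V$ on $S$ and $Z\asymp V'$ on $S'$. Then $\sigma\prec V^{-4}$, and
\[
\frac{V^{5/4}h(\sigma)}{\sigma^{1/2}}=V^{5/4}\big(\sigma^{1/2}+\sigma^{1/8}q^{-1/8}\big)\prec V^{-3/4}+V^{3/4}q^{-1/8}\prec1 .
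\]
The same holds for $S'$, so Lemma~\ref{hb} gives~\eqref{c2}.\qed

\begin{remark}
With a subconvex exponent $\theta\in[\frac16,\frac14)$ in~\eqref{useweyl}, the exponent $7/2$ in~\eqref{c1} becomes $2+1/(4\theta)>3$. In the next section, any exponent above $3$ passes the critical degree once $d$ is large. Thus Burgess's bound would already suffice for that.
\end{remark}

\section{The upper bounds}\label{s5}

We now prove Lemma~\ref{upper}.

\subsection{Systems in general position}

Put $s:=\lfloor d/2\rfloor$ and $Z_j(x):=Z(\mathbf a_j\cdot x)$. Since $Z\geq1$, we may add vectors in general position until $k\geq d+s$. This preserves~\eqref{range}. Let $I_0,I_1,I_2,J$ be disjoint subsets of $\{1,\dots,k\}$ of sizes $d-2s,s,s,s$. We claim that
\begin{equation}\label{block}
\E_{x\in\X^d}\prod_{j\in I_0}Z_j^4\prod_{j\in I_1\cup I_2}Z_j^{5/2}\prod_{j\in J}Z_j^{7/2}\prec1 .
\end{equation}
The exponents in~\eqref{block} add up to $4d+s/2$. Take the geometric mean of these integrands over all choices of the four sets. H\"older's inequality then gives~\eqref{hyp} with $2+\eta=(4d+s/2)/k$, and $\eta>0$ by~\eqref{range}.

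To prove~\eqref{block}, let $A_I$ be the matrix with rows $\mathbf a_j$, $j\in I$. Let $B_1$ be an integer $d\times s$ matrix of rank $s$ with $A_{I_0\cup I_2}B_1=0$. Define $B_2$ in the same way with $I_0\cup I_1$. By general position, the four $s\times s$ matrices
\[
A_{I_1}B_1,\qquad A_JB_1,\qquad A_{I_2}B_2,\qquad A_JB_2
\]
are non-singular. As $\X$ is cyclic, each of them acts on $\X^s$ with kernel and cokernel of size $O(1)$.

Replace $x$ by $x+B_1t_1+B_2t_2$, and average over $t_1,t_2\in\X^s$ with $x$ fixed. The factor indexed by $I_0$ does not change. The factors indexed by $I_i$ give a function $F_i(t_i)$, and $\|F_i\|_{8/5}\prec1$ by the fourth moment. Put
\[
G_i(y):=\sum_{t:\ A_JB_it=y}F_i(t)\qquad(y\in\X^s).
\]
This sum has $O(1)$ terms, so $\|G_i\|_{8/5}\prec1$. Apart from the factor indexed by $I_0$, the average over $t_1,t_2$ equals
\[
\E_{y,y'\in\X^s}\,G_1(y)G_2(y')\prod_{j\in J}Z(y_j+y_j'+\mathbf a_j\cdot x)^{7/2}.
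\]
By~\eqref{c1}, the operator $Kf(\chi):=\E_\psi Z(\chi\psi)^{7/2}f(\psi)$ has norm $\prec1$ from $L^{8/5}$ to $L^{8/3}$. So does its $s$-th tensor power, as one sees by treating one coordinate at a time and using Minkowski's inequality, since $8/5\leq8/3$. The last display is therefore $\prec1$, uniformly in $x$. Finally $|I_0|\leq1$, so the remaining average over $x$ is $\prec1$ by the fourth moment. This proves~\eqref{block}.

\subsection{The cyclic system}

Put $Z_i:=Z(\chi_i)$ and $Y_i:=Z(\chi_i\chi_{i+1})$. On the subgroup $\chi_1\cdots\chi_r=1$, the characters $\chi_1,\dots,\chi_{r-1}$ are independent and uniformly distributed.

By the fourth moment, $\|Z^{5/2}\|_{8/5}\prec1$, and multiplication by $Z$ has norm $\prec1$ from $L^{8/3}$ to $L^{8/5}$. Alternating this multiplication with $K$ gives
\[
\E\,(Z_1Z_{r-1})^{5/2}\,Z_2\cdots Z_{r-2}\,(Y_1\cdots Y_{r-2})^{7/2}\prec1 .
\]
Next, apply the operator in~\eqref{c2} to $Z^2$ a total of $r-2$ times, and pair the result with $Z^2$. This gives
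\[
\E\,(Z_1Z_{r-1})^{13/4}\,(Z_2\cdots Z_{r-2})^{5/2}\,(Y_1\cdots Y_{r-2})^2\prec1 .
\]
The total exponents of the $Z_i$ and of the $Y_i$ are $(r+2,\frac72(r-2))$ in the first bound and $(\frac52r-1,2(r-2))$ in the second. Give the two bounds the weights $t=(r+6)/(6r-12)\in(0,1)$ and $1-t$. Both totals then become $(9r-10)/4$. Applying H\"older's inequality to these bounds and all their cyclic shifts, we obtain~\eqref{hyp} with $2+\eta=(9r-10)/(4r)$. We have $\eta>0$ when $r\geq11$, which completes the proof of Lemma~\ref{upper}.

\section{Quadratic uniformity}\label{s6}

The Gowers $U^3$-norm of a function $f$ on a finite abelian group is defined by
\[
\|f\|_{U^3}^8:=\E_{x,h_1,h_2,h_3}\prod_{\omega\in\{0,1\}^3}\mathcal C^{|\omega|}f(x+\omega\cdot h),
\]
where $\mathcal C$ is complex conjugation. It is a norm, it dominates $|\E f|$, and it is unchanged when $f$ is multiplied by a character of the group. Set
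\[
W_H(\chi):=\sum_{\hgt(b)\leq H}c(b)\chi(b).
\]

\begin{lemma}\label{u3}
For $1\leq H\leq q^{1/500}$ we have $\|W-W_H\|_{U^3}\prec H^{-1/8}$.
\end{lemma}

For $\beta:\F_q^\times\to\mathbb C$, orthogonality gives
\begin{equation}\label{dual}
\Big\|\sum_z\beta(z)\chi(z)\Big\|_{U^3(\X)}^8=\sum_{h\in\F_q^\times}\E_\psi\Big|\sum_z\beta(z)\overline{\beta(z/h)}\psi(z)\Big|^4=(q-1)^4\|\beta\|_{U^3(\F_q^\times)}^8 .
\end{equation}
This is the Fourier invariance of the $U^3$-norm (cf.~\cite{ET}). We first treat the terms of height close to $q$.

\subsection{Hecke points}

Write $u(\theta):=\left(\begin{smallmatrix}1&\theta\\0&1\end{smallmatrix}\right)$ and $t(y):=\operatorname{diag}(y^{1/2},y^{-1/2})$. Fix a left-invariant Riemannian metric on $\SL_2(\R)$. Let $\mu$ be the invariant probability measure on $\Gamma_0(D)\backslash\SL_2(\R)$. The next lemma is a standard form of Hecke equidistribution (cf.~\cite{COU}).

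\begin{lemma}\label{hecke}
Let $q\nmid D$ and $\Lambda\geq1$. Let $\Psi$ be a $\Lambda$-Lipschitz function on $\Gamma_0(D)\backslash\SL_2(\R)$ with $|\Psi|\leq1$. Then
\[
\E_{z\bmod q}\Psi\big(u(z/q)t(1/q)\big)=\int_0^1\Psi\big(u(\theta)t(1/q)\big)d\theta+O\big((\Lambda^3D^2q^{-1/2})^{1/5}\big).
\]
\end{lemma}

\begin{proof}
Consider the Hecke operator
\[
T_q\Psi(g):=\frac1{q+1}\Big(\Psi(t(q)g)+\sum_{z\bmod q}\Psi\big(u(z/q)t(1/q)g\big)\Big).
\]
On the functions of mean zero in $L^2(\mu)$ it has norm $O(q^{-1/4})$, uniformly in $D$. Indeed, the normalized Hecke eigenvalues of the cusp forms and unitary Eisenstein series are at most $2q^{7/64}$ in absolute value~\cite[Appendix~2]{Kim}.

Let $\xi:=|T_q\Psi(1)-\int\Psi\,d\mu|$. The function $T_q\Psi$ is again $\Lambda$-Lipschitz. So it differs from its mean by at least $\xi/2$ on the ball of radius $\xi/(2\Lambda)$ about the identity. The image of this ball has measure $\gg(\xi/\Lambda)^3D^{-2}$. Comparing $L^2$-norms gives $\xi^5\ll\Lambda^3D^2q^{-1/2}$.

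Thus the average over $z$ equals $\int\Psi\,d\mu$ up to the stated error. Now apply this to $g\mapsto\Psi(gu(v))$ and integrate over $0\leq v\leq1$. Since $t(1/q)u(v)=u(v/q)t(1/q)$, the integral over $\theta$ satisfies the same approximation.
\end{proof}

\subsection{The terms of large height}

\begin{lemma}\label{long}
Let $M,N\geq\frac12$ with $MN\prec q$. Let $\phi$ be a real smooth function supported in $[1,2]^2$, such that $\phi$ and its first derivatives are $\prec1$. Put
\[
F(z):=\sum_{\substack{(m,n)=1\\m\equiv zn\bmod q}}\phi\Big(\frac mM,\frac nN\Big)\qquad(z\in\F_q^\times).
\]
Then $\|F-\E F\|_{U^3(\F_q^\times)}\prec q^{-1/800}$.
\end{lemma}

\begin{proof}
Replacing $z$ by $z^{-1}$ if necessary, we may assume that $M\geq N$. In particular $n<q$. Put $y:=M/(Nq)\geq1/q$ and $\rho:=(MN/q)^{1/2}\prec1$. Define
\[
\Phi(g):=\sum_{v\in\Z^2\text{ primitive}}\phi\Big(\frac{(vg)_2}\rho,\frac{(vg)_1}\rho\Big),\qquad f(\theta):=\Phi(u(\theta)t(y)),
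\]
where $v$ is a row vector. Writing $v=(n,l)$ and $m=zn+lq$, we find that $F(z)=f(z/q)$.

The function $\Phi$ is left $\SL_2(\Z)$-invariant. Its defining sum has $O(1+\rho^2)$ non-zero terms, by the triangle argument in Lemma~\ref{ls}. So $\Phi$ and its Lipschitz constant are $\prec1$, and $f'\prec1/y$. Subtract a constant from $\Phi$, $f$ and $F$ so that $\int_0^1f=0$. Since $|\E F|\leq\|F\|_{U^3}$, it now suffices to prove that
\[
\|F\|_{U^3}^8\prec R^{-1},\qquad R:=q^{1/100}.
\]

\emph{Step 1: small primes.} Let $p_{i,0},p_{i,1}$ ($i=1,2,3$) run independently over the set $\mathcal P$ of primes in $[R,2R]$. Put $p_\omega:=p_{1,\omega_1}p_{2,\omega_2}p_{3,\omega_3}$. Then
\begin{equation}\label{box}
\|F\|_{U^3}^8\leq\E_{p}\,\E_{z\in\F_q^\times}\prod_{\omega\in\{0,1\}^3}F(p_\omega z).
\end{equation}
Indeed, if two of the three pairs are fixed, the remaining average has the form $\E_z(\E_{p\in\mathcal P}G(pz))^2$ with $G$ real. This is at least $(\E G)^2$, which is its value when the third pair runs over all of $\F_q^\times$. Making this replacement for each pair in turn gives~\eqref{box}.

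\emph{Step 2: passing to the circle.} We claim that for each choice of the six primes
\begin{equation}\label{riem}
\E_{z\in\F_q^\times}\prod_\omega f(p_\omega z/q)-\int_0^1\prod_\omega f(p_\omega\theta)\,d\theta\prec R^{-1}.
\end{equation}
Including $z=0$ costs $\prec1/q$. If $qy\geq R^4$, the claim follows by comparing a Riemann sum with its integral, because the integrand has derivative $\prec R^3/y$.

If $1\leq qy<R^4$, let $D\ll R^6$ be the product of the six primes, and put
\[
\Psi(g):=\prod_\omega\Phi\big(t(p_\omega)\,g\,t(qy/p_\omega)\big).
\]
This function is left $\Gamma_0(D)$-invariant. It is $\prec1$, and its Lipschitz constant is $\prec R^7$. Moreover $\Psi(u(\theta)t(1/q))=\prod_\omega f(p_\omega\theta)$. Lemma~\ref{hecke} bounds the difference in~\eqref{riem} by $\prec(R^{33}q^{-1/2})^{1/5}\leq R^{-1}$.

\emph{Step 3: the integral.} Let $G$ be a real function on $\R/\Z$ with $G\prec1$ and $G'\prec q^2$. An integer $l\neq0$ has $O(\log2|l|)$ prime factors. So Parseval's identity and Cauchy--Schwarz give
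\begin{align*}
\E_{p,p'\in\mathcal P}\Big|\int_0^1G(p\theta)G(p'\theta)\,d\theta-\Big(\int_0^1G\Big)^2\Big|
&\leq\frac1{|\mathcal P|^2}\sum_{l\neq0}\Big(\sum_{p\in\mathcal P,\ p\mid l}|\widehat G(l/p)|\Big)^2\\
&\ll\frac1{|\mathcal P|}\sum_{l\neq0}\log(4R|l|)\,|\widehat G(l)|^2\prec R^{-1}.
\end{align*}
Apply this to the three pairs of primes in turn. On average over the primes, the integral in~\eqref{riem} differs from $(\int_0^1f)^8=0$ by $\prec R^{-1}$. With~\eqref{box} and~\eqref{riem}, this proves the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{u3}}

In Lemma~\ref{afe}, write $b=\pm m/n$ and insert smooth partitions of unity that localize $m$ to $[M,2M]$ and $n$ to $[N,2N]$. The boxes with $MN>q^{1+\eps}$ are negligible. Call one of the remaining $O(\log^2q)$ boxes \emph{long} if $MN>q/H$. Let $W'$ be the total contribution of the boxes that are not long. Since $W(\chi_0)=0$, up to a negligible error we have on all of $\X$
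\[
W=W'-W'(\chi_0)1_{\chi=\chi_0}+\sum_{\pm}\sum_{\text{long boxes}}\frac{\chi(\pm1)}{\sqrt{MN}}\sum_{z\in\F_q^\times}(F(z)-\E F)\chi(z),
\]
where each $F$ is as in Lemma~\ref{long}.

By~\eqref{dual} and that lemma, each long box has $U^3$-norm $\prec H^{1/2}q^{-1/800}\leq H^{-1/8}$. Also $W'(\chi_0)\prec(q/H)^{1/2}$ and $\|1_{\chi=\chi_0}\|_{U^3}=(q-1)^{-1/2}$. So the second term has norm $\prec H^{-1/2}$.

Finally, $W'-W_H$ is a sum of $O(\log q)$ polynomials $B$. Each is supported on $\hgt(b)\asymp T$ for some $H\ll T\ll q/H$, and has coefficients $\prec T^{-1/2}$. Write $B=\sum_{z\in\F_q^\times}\beta(z)\chi(z)$. The count in Lemma~\ref{ls} gives $\beta(z)\prec T^{-1/2}$ and $\sum_z|\beta(z)|^2\prec1$. By~\eqref{dual}, Parseval's identity and Lemma~\ref{ls} with $\ell=2$,
\begin{align*}
\|B\|_{U^3}^8&\leq\sum_h\Big(\sum_z|\beta(z)\beta(z/h)|\Big)^2\sum_z|\beta(z)\beta(z/h)|^2\\
&\prec\frac1T\,\Big\|\sum_z|\beta(z)|\chi(z)\Big\|_4^4\prec\frac1T\Big(1+\frac{T^2}q\Big)\ll\frac1H .
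\end{align*}
The triangle inequality completes the proof.\qed

\section{Extracting the main term}\label{s7}

In this section we prove Theorem~\ref{t4}. We need the generalized von Neumann inequality. Its proof is included because the coefficients of our forms need not be invertible modulo $q-1$.

\begin{lemma}\label{gvn}
Let $\A$ have complexity at most two. For all $f_1,\dots,f_k:\X\to\mathbb C$ and each $j$,
\[
\E_{x\in\X^d}\prod_{l=1}^kf_l(\mathbf a_l\cdot x)\ll\|f_j\|_{U^3}\prod_{l\neq j}\|f_l\|_\infty .
\]
\end{lemma}

\begin{proof}
We may assume that $\|f_l\|_\infty\leq1$ for $l\neq j$. Rescale $u_1,u_2,u_3$ so that $\mathbf a_j\cdot u_i=\kappa\neq0$ for all $i$. Replace $x$ by $x+t_1u_1+t_2u_2+t_3u_3$, and average over $t\in\X^3$ with $x$ fixed.

Each factor with $l\neq j$ is independent of at least one $t_i$. Three applications of Cauchy--Schwarz therefore bound this average by the $U^3$-norm of $f_j(\mathbf a_j\cdot x+\cdot)$ on the subgroup $\kappa\X$. This subgroup has index $O(1)$, so the norm is $\ll\|f_j1_{\mathbf a_j\cdot x+\kappa\X}\|_{U^3(\X)}$. The indicator of a coset is an average of characters multiplied by constants of modulus one. Hence the last norm is at most $\|f_j\|_{U^3}$.
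\end{proof}

\subsection{Shortening the factors}

Let $H:=q^{c}$, where $0<c\leq1/500$ is small in terms of $\A$ and $\eta$. Put $\Omega:=Z^2(1+|W_H|)$. Then $\Omega$ dominates $1$, $W$, $|W_H|$ and $|W-W_H|$. A subscript $j$ will denote evaluation at $\bchi^{\mathbf a_j}$.

By Lemma~\ref{ls}, $\|W_H\|_{2\ell}\prec1$ for every integer $\ell\leq1/c$. So if $c$ is small enough, H\"older's inequality and~\eqref{hyp} give
\begin{equation}\label{room}
\E\prod_j\Omega_j^{1+\eta/4}\prec1 .
\end{equation}
We have the telescoping identity
\[
M_\A(q)-\E\prod_j(W_H)_j=\sum_{j=1}^k\E\Big[(W-W_H)_j\prod_{l<j}(W_H)_l\prod_{l>j}W_l\Big].
\]
Let $Y:=H^{1/(8k)}$. In the $j$-th term, multiply each factor with $l\neq j$ by the indicator of $\Omega_l\leq Y$. By~\eqref{room}, this changes the term by $\prec Y^{-\eta/4}$. By Lemmas~\ref{gvn} and~\ref{u3}, the truncated term is $\prec Y^{k-1}H^{-1/8}=Y^{-1}$. Thus
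\begin{equation}\label{short}
M_\A(q)-\E\prod_j(W_H)_j\prec Y^{-\eta/4}+Y^{-1}.
\end{equation}

\subsection{The diagonal terms}

By orthogonality, $\E\prod_j(W_H)_j$ is the sum of $c(b_1)\cdots c(b_k)$ over the rationals of height at most $H$ that satisfy
\[
\prod_jb_j^{a_{j,i}}\equiv1\pmod q\qquad(1\leq i\leq d).
\]
For $c$ small, these products have height less than $q/2$, so the congruences are equalities.

Let $\mathcal B$ be the set of all solutions of these equalities in $(\Q^\times)^k$. For $b\in\mathcal B$ and a prime $p$, the valuations $v_j=\operatorname{ord}_p(b_j)$ satisfy $\sum_jv_j\mathbf a_j=0$. The $\mathbf a_j$ are non-zero and pairwise non-proportional, so either $v=0$ or $\sum_j|v_j|\geq3$. Hence
\begin{equation}\label{rankin}
\sum_{b\in\mathcal B}\prod_j\hgt(b_j)^{-2/5}\leq2^k\prod_p\big(1+O(p^{-6/5})\big)<\infty .
\end{equation}
In particular~\eqref{poly} converges absolutely. By~\eqref{cw} and~\eqref{rankin}, replacing each $c(b_j)$ by $w_{\log q}(b_j)$ costs $\prec(H/q)^{1/4}$. Since $w_{\log q}(b)\ll\hgt(b)^{-9/20}\log q$, removing the height restrictions then costs $\prec H^{-1/20}$. Together with~\eqref{short}, this gives
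\[
M_\A(q)=P_\A(\log q)+O(q^{-\delta})
\]
for some $\delta>0$.

The coefficient of $x^k$ in $P_\A(x)$ comes from the tuples with all $b_j>0$. It equals
\[
\prod_p\ \sum_{\substack{v\in\Z^k\\\sum_jv_j\mathbf a_j=0}}p^{-(|v_1|+\dots+|v_k|)/2}\geq1 .
\]
This is~\eqref{lead}, because $\sum_{v\in\Z}p^{-|v|/2}e^{2\pi iv\theta}=(1-1/p)\,|1-e^{2\pi i\theta}/\sqrt p|^{-2}$. Theorem~\ref{t4} is proved, and with it Theorems~\ref{t1} and~\ref{t2}.\qed

\end{document}
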